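\documentclass[twoside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Hypersurfaces of Dini continuous scalar curvature]
{Interior curvature estimates for hypersurfaces of Dini continuous
scalar curvature in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain interior curvature estimates in every dimension for Lipschitz
graphs satisfying $\sigma_2(\kappa)=f(X,\nu)>0$, where $f$ is only Dini
continuous. No convexity is assumed, and the Dini condition cannot be
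weakened. For H\"older continuous $f$ we get interior $C^{2,\alpha}$
estimates. The main tool is a maximum principle for the variance of
probability measures carried by the hypersurface.
\end{abstract}
\maketitle

\section{Introduction}

By the Gauss equation, the scalar curvature of a hypersurface
$M^n\subset\R^{n+1}$ with principal curvatures
$\kappa=(\kappa_1,\dots,\kappa_n)$ is twice
\[
\sigma_2(\kappa)=\sum_{i<j}\kappa_i\kappa_j .
\]
Let $M$ be a graph $X=(x,u(x))$ over a ball, with upward unit normal
$\nu$. We ask which regularity of $f$ is needed for the equation
\begin{equation}\label{eq:main}
\sigma_2(\kappa)=f(X,\nu)>0
\end{equation}
to have a purely interior curvature estimate.

The question goes back to the Weyl embedding problem. For $n=2$,
equation \eqref{eq:main} is of Monge--Amp\`ere type, and the interior
estimate is due to Heinz \cite{Heinz}. The examples of Pogorelov
\cite{Pog} and Urbas \cite{Urbas} exclude such an estimate for the
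$\sigma_k$ equations with $k\ge3$. This leaves the case $k=2$.

For the Hessian equation $\sigma_2(D^2u)=1$, the estimate was proved by
Warren--Yuan \cite{WY} for $n=3$, by Shankar--Yuan \cite{SY} for $n=4$,
and by Li--Wu \cite{LW} for all $n$. Chen--Zhou--Zhu \cite{CZZ} then
treated H\"older continuous right hand sides $f(x)$, and
Hung--Liu--Trudinger \cite{HLT} treated Dini continuous ones.

Less is known for \eqref{eq:main}, whose operator also depends on the
gradient. Guan--Qiu \cite{GQ} proved the estimate under a convexity
condition. Qiu \cite{Qiu} removed this condition for $n=3$ and
$f\in C^2$. Fan--Shankar \cite{FS} treated $n=4$ and $f=1$, with a
constant depending on the modulus of continuity of $Du$. Recently
Qiu--Yan \cite{QY} settled the case $f=1$ in all dimensions. They state
that their method extends to smooth $f(X,\nu)$, with constants expected
to involve $\|f\|_{C^2}$, and that it leaves open the analogue of
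\cite{CZZ}. Lipschitz right hand sides have been handled for convex
solutions by Chen--Jian--Zhou \cite{CJZ} and for semiconvex solutions by
Liang \cite{Liang}.

Here we determine exactly the moduli of continuity of $f$ for which the
estimate holds. A \emph{modulus} is a continuous, concave, nondecreasing
function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. We assume that on
$B_{10}\times\R\times\mathbb S^n$, for some $\lambda>0$,
\begin{equation}\label{eq:f}
\lambda\le f\le\lambda^{-1},\qquad
|f(X,\nu)-f(\tilde X,\tilde\nu)|\le\omega(|X-\tilde X|+|\nu-\tilde\nu|).
\end{equation}

\begin{thm}\label{thm:main}
Let $n\ge2$, and let $f$ satisfy \eqref{eq:f} with
\begin{equation}\label{eq:dini}
\int_0^1\frac{\omega(r)}{r}\,dr<\infty .
\end{equation}
Let $u$ be a viscosity solution of \eqref{eq:main} in
$B_{10}\subset\R^n$ with Lipschitz constant at most $L$. Then
$u\in C^{1,1}_{\rm loc}(B_{10})$ and
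\begin{equation}\label{eq:est}
\|\kappa\|_{L^\infty(B_{1/2})}\le C(n,L,\lambda,\omega).
\end{equation}
If $\omega(r)=K_0r^\alpha$ with $0<\alpha<1$, then
$u\in C^{2,\alpha}_{\rm loc}(B_{10})$ and
\begin{equation}\label{eq:schauder}
\|D^2u\|_{C^\alpha(B_{1/2})}\le C(n,L,\lambda,K_0,\alpha).
\end{equation}
\end{thm}

Conversely, we have

\begin{thm}\label{thm:sharp}
Let $n\ge2$, and let $\omega$ be any modulus for which \eqref{eq:dini}
fails. Then there are $L,\lambda>0$, functions $f_j$ satisfying
\eqref{eq:f}, and smooth convex solutions $u_j$ of
$\sigma_2(\kappa)=f_j(X,\nu)$ in $B_{10}$, such that $|Du_j|\le L$ and
$|\kappa[u_j](0)|\to\infty$.
\end{thm}

\begin{rem}
The mean curvature of a $C^2$ solution of \eqref{eq:main} never vanishes.
After a reflection it is positive, and $u$ is then a viscosity solution
in the sense of Definition \ref{def:visc}. So Theorem \ref{thm:main}
contains the curvature estimates of \cite{Qiu} and \cite{QY}, and
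\eqref{eq:schauder} answers the question left open in \cite{QY}. Neither
result is used in the proof.
\end{rem}

Let us explain the method and its sources. The arguments of
\cite{Qiu,FS,QY} rest on a Jacobi inequality for the mean curvature,
which is obtained by differentiating the equation twice. We do not
differentiate \eqref{eq:main} at all. Instead we prove that every
probability measure $\mu$ on $M$, with barycenter $P=(z,P_{n+1})$,
satisfies
\[
\int|X-P|^2\,d\mu\ \ge\ \varepsilon\,w(P)^\beta\,(P_{n+1}-u(z)),
\]
where $w$ is a cutoff function. For measures with two atoms this bounds
the second differences of $u$. The point of allowing all measures is
that an extremal one is carried by a ball inscribed in the epigraph. The
tangent spaces at the contact points can then be compared through linear
contractions, and contractions can only increase $\sigma_2$
(Lemma \ref{lem:contract}).

Maximum principles in several points go back to Korevaar \cite{Kor83}
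and Ishii--Lions \cite{IL}. Our argument is related to the convex
envelope method of Alvarez--Lasry--Lions \cite{ALL} and to the inscribed
balls of Andrews \cite{And}. Closest in purpose is the three-point
maximum principle of \cite{HLT} for Hessian equations. The weight
$w^\beta$, and a division into two cases according to the smallest
eigenvalue, are modelled on the Pogorelov type estimates of
\cite{CW,SUW}.

The cutoff is built from a comparison graph of smaller constant
curvature. This idea, with the scheme of separating the two graphs on a
small ball and then spreading the separation by a barrier, is due to
Li--Wu \cite{LW}. Qiu--Yan \cite{QY} carried it over to the curvature
equation by pairing points of the two graphs and rotating one tangent
space onto the other, and we use this device too. We include a short
proof of the separation, which linearizes along a family of comparison
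graphs and applies to viscosity solutions.

\section{Preliminary Lemmas}

We identify quadratic forms on a Euclidean space with symmetric
operators, and write $A(\xi)$ for $A\xi\cdot\xi$.

\begin{defn}
For an $n\times n$ matrix $A$, let
$\sigma_2(A)=\frac12((\tr A)^2-\tr A^2)$ and $T(A)=(\tr A)I-A$. The cone
$\Gamma_2$ consists of the symmetric matrices with $\tr A>0$ and
$\sigma_2(A)>0$.
\end{defn}

We have
\begin{equation}\label{eq:expand}
\sigma_2(A+B)=\sigma_2(A)+\tr(T(A)B)+\sigma_2(B),
\end{equation}
and G\aa rding's inequality \cite{Gar} states that
\begin{equation}\label{eq:garding}
\tr(T(A)B)\ge2\sqrt{\sigma_2(A)\sigma_2(B)},\qquad
A,B\in\overline\Gamma_2 .
\end{equation}
Thus $\sqrt{\sigma_2}$ is concave on the convex cone $\Gamma_2$. Adding
an element of $\overline\Gamma_2$, for instance a nonnegative matrix,
preserves $\Gamma_2$ and does not decrease $\sigma_2$. If $A\in\Gamma_2$
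has eigenvalues $\kappa_1\ge\dots\ge\kappa_n$ and trace $H$, then
$H^2=|A|^2+2\sigma_2(A)$ gives
\begin{equation}\label{eq:basic}
|A|<H,\qquad \frac{\sigma_2(A)}{H}I\le T(A)\le2HI,\qquad
H-\kappa_i\ge\frac H4\quad(i\ge2).
\end{equation}

The next two lemmas take the place of the Jacobi inequality.

\begin{lem}\label{lem:contract}
Let $E_0,E_1$ be Euclidean spaces of dimension $n$. Let $A\in\Gamma_2$
be a form on $E_1$ with $B:=I-A\ge0$. Suppose that a linear map
$J:E_0\to E_1$ and a vector $j\in E_1$ satisfy
\[
|J\eta+tj|^2\le|\eta|^2+t^2\qquad(\eta\in E_0,\ t\in\R).
\]
Then $G=I-J^*BJ$ belongs to $\Gamma_2$, and
$\sigma_2(G)\ge\sigma_2(A)\,(1+B(j)/n)$.
\end{lem}

\begin{proof}
Taking adjoints gives $JJ^*+j\otimes j\le I$. The form $G$ has the same
eigenvalues as
\[
I-B^{1/2}JJ^*B^{1/2}\ \ge\ A+B^{1/2}j\otimes B^{1/2}j .
\]
Now use \eqref{eq:expand}, \eqref{eq:basic} and $\tr A\le n$.
\end{proof}

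\begin{lem}\label{lem:rankone}
Let $G\in\Gamma_2$ with $G\ge-\frac25I$. Let $d\in\R^n$ and
$g=I+\frac54d\otimes d$. Then $G'=g^{1/2}Gg^{1/2}+\frac12d\otimes d$
belongs to $\Gamma_2$, and $\sigma_2(G')\ge\sigma_2(G)$.
\end{lem}

\begin{proof}
Put $Q=\frac54G+\frac12I\ge0$. Since $g$ commutes with $d\otimes d$, we
have $g^{1/2}G'g^{-1/2}=G+d\,(Qd)^{\mathsf T}$. The last term has rank at
most one, so
\[
\tr G'=\tr G+Q(d),\qquad \sigma_2(G')=\sigma_2(G)+Qd\cdot T(G)d .
\]
The matrices $Q$ and $T(G)$ are nonnegative and commute, which proves
the lemma.
\end{proof}

For a $C^2$ function $\phi$ we put $W=\sqrt{1+|D\phi|^2}$ and
$\nu[\phi]=(-D\phi,1)/W$. We denote by $A[\phi]$ the second fundamental
form of its graph, regarded as a form on the Euclidean space
$\nu[\phi]^\perp$, with the sign that makes it nonnegative for convex
$\phi$. We call $\phi$ \emph{admissible} if $A[\phi]\in\Gamma_2$
everywhere.

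\begin{defn}\label{def:visc}
A continuous function $u$ is a \emph{viscosity solution} of
\eqref{eq:main} if the following holds for $\phi\in C^2$ at every point
$X=(x,u(x))$. If $\phi$ touches $u$ from above at $x$, then
$A[\phi]\in\Gamma_2$ and $\sigma_2(A[\phi])\ge f(X,\nu[\phi])$ there. If
$\phi$ touches $u$ from below at $x$ and $A[\phi]\in\Gamma_2$ there, then
$\sigma_2(A[\phi])\le f(X,\nu[\phi])$ there.
\end{defn}

For $u\in C^2$, the next lemma is just the second derivative test, and
the $A_i$ are the second fundamental forms of $M$.

\begin{lem}\label{lem:sums}
Let $M$ be the graph of a viscosity solution over an open set. Let $F$
be a $C^2$ function near a point $(X_0,\dots,X_k,m)$ of
$(\R^{n+1})^{k+1}\times\R^l$, whose restriction to $M^{k+1}\times\R^l$
has a local minimum at this point. Suppose that there
\[
D_{X_0}F=a_0\nu_0,\qquad D_{X_i}F=-a_i\nu_i\quad(1\le i\le k),
\]
where all $a_i>0$ and all $\nu_i$ are unit vectors with positive last
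component. Then for each $\epsilon>0$ there are forms $A_i$ on
$\nu_i^\perp$ such that
\begin{enumerate}
\item[(a)] $A_i\in\Gamma_2$ and $\sigma_2(A_i)\ge f(X_i,\nu_i)$ for
$i\ge1$;
\item[(b)] $\sigma_2(A_0)\le f(X_0,\nu_0)$ if $A_0\in\Gamma_2$;
\item[(c)] for all $\mathbf v=(\xi_0,\dots,\xi_k,\dot m)$ with
$\xi_i\perp\nu_i$,
\[
\sum_{i\ge1}a_iA_i(\xi_i)-a_0A_0(\xi_0)\le
D^2F(\mathbf v)+\epsilon|\mathbf v|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Apply the theorem on sums \cite[Theorem 3.2]{CIL} to the zero functions
on the locally compact sets $M,\dots,M,\R^l$. It gives matrices
$Q_0,\dots,Q_k$ and $Q'\ge0$ with
\[
\operatorname{diag}(Q_0,\dots,Q_k,Q')\le D^2F+\epsilon I,
\]
such that $(X_i,D_{X_i}F,Q_i)$ is a limit of triples $(X,p,Q)$ with
$X\in M$ and
\[
p\cdot(Y-X)+\tfrac12Q(Y-X)\ge o(|Y-X|^2)\qquad(Y\in M,\ Y\to X).
\]
Let $a>0$, let $\nu$ be a unit vector with $\nu_{n+1}>0$, and let
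$\delta>0$. If $p=-a\nu$, then $M$ is touched from above at $X$ by a
smooth graph with normal $\nu$ and second fundamental form
$a^{-1}(Q+\delta I)|_{\nu^\perp}$. If $p=a\nu$, it is touched from below
by one with second fundamental form $-a^{-1}(Q+\delta I)|_{\nu^\perp}$.
Conditions (a) and (b) are preserved under limits, because $f$ is
continuous and $f\ge\lambda$. So we may take
$A_i=a_i^{-1}Q_i|_{\nu_i^\perp}$ for $i\ge1$ and
$A_0=-a_0^{-1}Q_0|_{\nu_0^\perp}$.
\end{proof}

We also need two classical results for constant right hand sides. The
first is a special case of the existence theorem of Ivochkina \cite{Iv},
see also \cite{ILT}. The second is the gradient estimate of Korevaar
\cite{Kor87}.

\begin{lem}\label{lem:classical}
Let $n\ge3$.
\begin{enumerate}
\item[(i)] There is $t_*=t_*(n)\in(0,1]$ such that, for $0<t\le t_*$ and
any smooth boundary values on $\partial B_1$, the Dirichlet problem for
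$\sigma_2(\kappa[v])=t$ has a unique admissible solution
$v\in C^\infty(\overline B_1)$.
\item[(ii)] If $t\ge t_0>0$, this solution satisfies
$\sup_{B_{3/4}}|Dv|\le C(n,t_0,\osc v)$.
\end{enumerate}
\end{lem}

On the graph of such a solution $v$, let $e_1,\dots,e_n$ be an
orthonormal principal frame with $\kappa_1\ge\dots\ge\kappa_n$. Put
$T=T(A[v])$ and
\[
\cL=T^{ij}\nabla_i\nabla_j,\qquad K=\sum_iT^{ii}\kappa_i^2,\qquad
|\nabla h|_T^2=T^{ij}\nabla_ih\nabla_jh .
\]
The equations of Gauss, Weingarten and Codazzi give
$\nabla_i\nu=-\kappa_ie_i$, $\nabla_iT^{ij}=0$ and
\begin{equation}\label{eq:geom}
\cL X=2t\nu,\qquad(\cL+K)\nu=0,\qquad(\cL+K)(X\cdot\nu)=-2t .
\end{equation}
Since $\nu_{n+1}=1/W$, the operator
$\tilde\cL=\cL-2T^{ij}\nabla_i(\log W)\nabla_j$ satisfies
\begin{equation}\label{eq:drift}
\tilde\cL(Wh)=W(\cL+K)h .
\end{equation}
Under a variation of the graph with normal velocity $h\nu$, the
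derivative of $\sigma_2$ is $(\cL+K)h$.

\section{A cutoff function}

In this section and the next, $n\ge3$, $L\ge1$, and $u$ is an
$L$-Lipschitz viscosity solution in $B_3$ with $u(0)=0$. We put
\[
\Omega=\{(x,x_{n+1}):\ |x|\le1,\ u(x)\le x_{n+1}\le2L\}.
\]
Let $\cK$ be the set of quadratic forms on $\R^{n+1}$ whose restriction
to every hyperplane lies in $\overline\Gamma_2$. It is a closed convex
cone containing the nonnegative forms. We look for
$w\in C^\infty(\R^{n+1})$ and $c_0>0$ such that
\begin{equation}\label{eq:w}
\begin{cases}
|w|+|Dw|+|D^2w|\le1&\text{on }\Omega,\\
w<0&\text{on }\Omega\cap\{|x|=1\},\\
D^2w-c_0I\in\cK&\text{on }\Omega\cap\{w>0\}.
\end{cases}
\end{equation}

\begin{lem}\label{lem:cutoff}
Let $0<\delta\le1$. Let $v\in C^\infty(\overline B_1)$ be admissible,
with $v\ge u$ in $B_1$ and $v\le u+\delta$ on $\partial B_1$. Then there
are $w$ and $c_0=c_0(n,L,\delta)>0$ satisfying \eqref{eq:w}, with
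$w\ge c_0$ on $\Omega\cap\{x_{n+1}\le v(x)-7\delta\}$.
\end{lem}

\begin{proof}
For $x,y\in\partial B_1$ we have $|x-y|^2=2(1-x\cdot y)$, and hence
\[
v(y)\le u(x)+\delta+L|x-y|\le
u(x)+2\delta+\frac{L^2}{2\delta}(1-x\cdot y).
\]
The last expression is affine in $y$, and $v$ has positive mean
curvature. So it bounds $v(y)$ for all $y\in\overline B_1$. For the same
reason $v\le L+1$. With $L_1=L^2/\delta$ we conclude that
\[
v(y)\le u(x)+2\delta+L_1|x-y|
\]
whenever $x,y\in\overline B_1$ and at least one of them lies on
$\partial B_1$. Put $\Lambda=L_1^2/(4\delta)$ and
\[
\bar v(x)=\max_{y\in\overline B_1}\big(v(y)-\Lambda|x-y|^2\big),\qquad
w_0(X)=\bar v(x)-x_{n+1}.
\]
Then $\bar v$ is semiconvex, $|D\bar v|\le6\Lambda$ in $B_2$,
$\bar v\ge v$ in $\overline B_1$, and $\bar v\le u+3\delta$ on
$\partial B_1$. At points of the open set
$U=\{x\in B_1:\bar v>u+3\delta\}$, every maximizer $y$ lies in $B_1$.

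Suppose $w_0$ is twice differentiable at $X\in U\times\R$, and let $y$
be a maximizer. Let $W,\nu,A$ refer to the graph of $v$ at
$Y=(y,v(y))$. Then $Dw_0(X)=-W\nu$. Given a hyperplane $\Pi$, choose its
unit normal to make an angle $\theta\le\pi/2$ with $\nu$, and let
$\mathcal R$ be the plane rotation by $\theta$ taking this normal to
$\nu$. For $\xi\in\Pi$,
\[
|\mathcal R\xi-\xi|^2=\frac{(\xi\cdot\nu)^2}{\cos^2(\theta/2)}
\le2(Dw_0\cdot\xi)^2 .
\]
Move $X$ along a line with velocity $\xi$, and move $Y$ along a geodesic
of the graph with velocity $\mathcal R\xi$. Using the moving point $Y$ as
a competitor in the definition of $\bar v$, we get
\[
D^2w_0(\xi)\ge WA(\mathcal R\xi)-2\Lambda|\mathcal R\xi-\xi|^2
\ge WA(\mathcal R\xi)-4\Lambda(Dw_0\cdot\xi)^2 .
\]
Hence $D^2e^{4\Lambda w_0}\in\cK$ almost everywhere in $U\times\R$. By
local semiconvexity, the singular part of the distributional Hessian is
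nonnegative.

Choose $r=r(L,\delta)\in(0,1)$ so small that $w_0$ on $B_2\times\R$, and
$\bar v-u$ on $B_2$, change by at most $\delta/2$ over distances up to
$r$. Let $w_1$ be the mollification of
$e^{4\Lambda w_0}-e^{20\Lambda\delta}$ at scale $r$. If $X\in\Omega$ and
$w_1(X)\ge0$, then
\[
\bar v(x)-u(x)\ge w_0(X)\ge\tfrac92\delta .
\]
So $B_r(x)\subset U$, which gives $|x|<1$ and $D^2w_1(X)\in\cK$. On
$\Omega\cap\{x_{n+1}\le v-7\delta\}$ we have
$w_1\ge e^{26\Lambda\delta}-e^{20\Lambda\delta}=:2c_1$. Since
$|X|^2\le5L^2$ on $\Omega$, we may take for $w$ a small multiple,
depending on $n,L,\delta$, of $w_1-c_1+c_1|X|^2/(5L^2)$.
\end{proof}

To make $w$ positive above the origin we need the following Harnack type
inequality. Its constant does not involve the curvature.

\begin{lem}\label{lem:barrier}
Let $v$ be a smooth admissible solution of $\sigma_2(\kappa[v])=t$ on
$\overline B_{1/2}$, with $0<t_0\le t\le1$ and $|v|+|Dv|\le C_0$. Let
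$0<r<1/4$. If $\varphi\in C^2(\overline B_{1/2})$, $\varphi\ge0$ and
$\cL\varphi\le0$, then
\[
\inf_{B_{1/4}}\varphi\ge c(n,t_0,C_0,r)\inf_{B_r}\varphi .
\]
\end{lem}

The proof is a barrier computation and is given in the appendix.

\begin{thm}\label{thm:cutoff}
There are $w$ and $c_0=c_0(n,L,\lambda)\in(0,1)$ satisfying
\eqref{eq:w}, such that $w\ge c_0$ wherever $|x|\le1/8$ and
$u(x)\le x_{n+1}\le u(x)+c_0$.
\end{thm}

\begin{proof}
Let $t_0=\min(\lambda,t_*)/10$ and $0<\delta\le1$. Fix smooth boundary
values between $u$ and $u+\delta$ on $\partial B_1$. For
$t\in[t_0,3t_0]$, let $v_t$ be the solution given by Lemma
\ref{lem:classical}, and let $\Sigma_t$ be its graph. Since $t<\lambda$,
the function $u-v_t$ has no interior maximum. So $u\le v_t\le L+1$,
$\Sigma_t\subset\Omega$, and $|Dv_t|\le C$ in $B_{3/4}$. All constants in
this proof depend only on $n,L,\lambda$, and not on $\delta$.

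By the implicit function theorem and uniqueness, $v_t$ depends smoothly
on $t$. The function $\varphi=-\partial_tv_t/W$ on $\Sigma_t$ vanishes on
the boundary and satisfies $(\cL+K)\varphi=-1$. By \eqref{eq:drift} and
the maximum principle,
\begin{equation}\label{eq:phi}
\varphi>0,\qquad\cL\varphi\le-1\qquad\text{in }B_1 .
\end{equation}

Fix $\chi\in C_0^\infty(B_{1/4})$ equal to $1$ on $B_{1/8}$. We multiply
\eqref{eq:phi} by $\chi^2/\varphi$ and integrate by parts. By
\eqref{eq:basic} and $H=\operatorname{div}(Dv_t/W)$,
\[
\int_{\Sigma_t}\frac{\chi^2}{\varphi}\le
\int_{\Sigma_t}|\nabla\chi|_T^2\le C\int_{B_{1/4}}H\,dx\le C .
\]
The Cauchy--Schwarz inequality gives $\int_{B_{1/8}}\varphi\,dx\ge c$.
Integrating $-\partial_tv_t\ge\varphi$ over $[t_0,2t_0]$, we find
$y_0\in B_{1/8}$ and a constant $\delta_1\in(0,1]$ with
$v_{t_0}(y_0)-v_{2t_0}(y_0)\ge8\delta_1$. By monotonicity in $t$ and the
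gradient bound, there is a constant $r\in(0,1/4)$ such that
\begin{equation}\label{eq:seed}
v_t\le v_{t_0}-7\delta_1\quad\text{in }B_r(y_0),\qquad t\in[2t_0,3t_0].
\end{equation}

Now assume $\delta\le\delta_1$ and $t\in[2t_0,3t_0]$. Let $\tilde w$ be
given by Lemma \ref{lem:cutoff} for $v_{t_0}$ and $\delta_1$. On
$\Sigma_t\cap\{\tilde w>0\}$, by \eqref{eq:garding} and \eqref{eq:geom},
\[
\cL\tilde w\ge2t\,D\tilde w\cdot\nu>-1 .
\]
Also $\tilde w<0$ on $\partial\Sigma_t$. So $\varphi-\tilde w$ has no
negative minimum, and \eqref{eq:seed} yields $\varphi\ge c$ in
$B_r(y_0)$. Lemma \ref{lem:barrier}, centered at $y_0$, gives
$\varphi\ge c$ on $\overline B_{1/8}$. Integrating in $t$ once more,
\[
v_{2t_0}-u\ge v_{2t_0}-v_{3t_0}\ge8\delta_2\quad\text{on }
\overline B_{1/8},
\]
where $\delta_2\in(0,\delta_1]$ does not depend on $\delta$. Finally we
choose $\delta=\delta_2$, apply Lemma \ref{lem:cutoff} to $v_{2t_0}$, and
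decrease $c_0$ so that $c_0<\delta_2$.
\end{proof}

\section{A variance inequality}

Let $M$ be the graph of $u$ over $\overline B_2$. For a probability
measure $\mu$ on $M$, we denote its barycenter and its variance by
\[
P=(z,P_{n+1})=\int X\,d\mu,\qquad q=\int|X-P|^2\,d\mu .
\]

\begin{thm}\label{thm:var}
Assume \eqref{eq:f}, \eqref{eq:dini} and \eqref{eq:w}. There are
$\beta,\varepsilon>0$, depending only on $n,L,\lambda,c_0,\omega$, such
that
\begin{equation}\label{eq:var}
q\ge\varepsilon\,w(P)^\beta\,(P_{n+1}-u(z))
\end{equation}
for every $\mu$ with $P\in\Omega$ and $w(P)>0$.
\end{thm}

\begin{proof}
We use a convex function $\psi\in C^1[0,\infty)\cap C^2(0,\infty)$ with
\begin{equation}\label{eq:psi}
\psi(0)=0,\qquad1\le\psi'\le1.01 .
\end{equation}
In this proof $c$ and $C$ depend only on $n,L,\lambda,c_0$. In particular
they do not depend on $\psi,\beta,\varepsilon$. We always assume that
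$\beta\ge\max(10,12/c_0)$, and that $\beta^2\varepsilon$ is sufficiently
small in terms of $n,L,\lambda,c_0$. At the end we choose first $\psi$,
then $\beta$, and then $\varepsilon$.

\medskip\noindent\emph{Step 1. An extremal configuration.}
For $V=(V',V_{n+1})\in\R^{n+1}$, let
\[
N(V)=\sqrt{V_{n+1}^2-4L^2|V'|^2}\quad\text{if }V_{n+1}>2L|V'|,
\]
and $N(V)=0$ otherwise. Let $\rho=\varepsilon w_+^\beta$ on $\Omega$, and
$\rho=0$ elsewhere. Let $\Psi(s,\rho)=\rho^2\psi(s/\rho)$ if $s,\rho>0$,
and $\Psi=0$ otherwise. For $Z\in M$ and $\tau\ge0$ put
\[
F_\tau(\mu,Z)=q-\Psi\big(N(P-Z)-\tau,\ \rho(P)\big).
\]
If $V=P-Z$ satisfies $N(V)>0$, the Lipschitz bound gives
\begin{equation}\label{eq:height}
0<\tfrac12V_{n+1}\le V_{n+1}-L|V'|\le P_{n+1}-u(z)\le L\sqrt q .
\end{equation}
In that case $P$ lies above $M$, and $P\in\Omega$ unless $|z|>1$. Since
$w<0$ on $\Omega\cap\{|x|=1\}$, the function $F_\tau(\mu,Z)$ is
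continuous in $(\tau,\mu,Z)$, for the weak topology on measures.

Suppose that \eqref{eq:var} fails for some $\mu$. Then $F_0<0$ for this
$\mu$ and $Z=(z,u(z))$. For large $\tau$ we have $F_\tau\ge0$
everywhere. Let $\tau>0$ be the smallest value with this property, and
write $F=F_\tau$. If $F_{\tau'}<0$ at some configuration, then
$N>\tau'$ there, so $q\ge(\tau'/2L)^2$ by \eqref{eq:height}. Letting
$\tau'\uparrow\tau$ and using compactness, we obtain $(\mu,Z)$ with
\[
F(\mu,Z)=0=\min F,\qquad q>0 .
\]
From now on we work at this configuration. Put $s=N(V)-\tau>0$ and
$y=s/\rho$. From $q=\rho^2\psi(y)$ and \eqref{eq:height},
\begin{equation}\label{eq:size}
\rho^2y\le q\le2\rho^2y,\qquad0<y\le8L^2,\qquad
|V|\le C\sqrt q\le C\varepsilon .
\end{equation}
So $P$ is interior to $\Omega$, and $Z$ is an interior point of $M$.

The point $Z$ maximizes $N(P-\cdot)$ on $M$. Hence the function
\[
x\mapsto P_{n+1}-\sqrt{N(V)^2+4L^2|z-x|^2}
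\]
touches $u$ from below at $Z$, and its slope $4L^2|V'|/V_{n+1}$ there is
at most $L$. It follows that at $V$
\begin{equation}\label{eq:N}
DN=a\nu_0,\qquad1\le a\le C,\qquad|D^2N|\le C/s,
\end{equation}
where $\nu_0$ is a unit vector with positive last component. Put
$\Pi=\nu_0^\perp$ and $e=V/N(V)$. Then $|e|\le C$ and $DN\cdot e=1$.

Next we differentiate $\Psi(s,\rho(P))$ in $P$ with $s$ held fixed.
Regard $\Theta=\sqrt\Psi$ as a function of $w$. Put
$k=y\psi'/\psi\in[1,1.01]$ and $\theta=1-k/2\in[0.495,0.5]$. Then
\[
\frac{w\Theta_w}{\Theta}=\beta\theta,\qquad
\frac{w^2\Theta_{ww}}{\Theta}
=\beta^2\Big(\theta^2+\frac{k-k^2}{2}+\frac{y^2\psi''}{2\psi}\Big)
-\beta\theta\ \ge\ \frac34\beta^2\theta^2 .
\]
With $p=\Theta_wDw$ and $b=\Theta\Theta_w$, this gives
\begin{equation}\label{eq:DPsi}
\tfrac12D_P\Psi=\sqrt q\,p,\qquad
\tfrac12D_P^2\Psi\ge\tfrac74\,p\otimes p+b\,D^2w .
\end{equation}
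Since $w\le1$ and $\rho\le\varepsilon w$,
\begin{equation}\label{eq:pb}
b\ge\frac{\beta q}{3},\qquad
|p|^2+b\le\frac{\beta^2q}{w^2}\le2\beta^2\varepsilon^2y .
\end{equation}

\medskip\noindent\emph{Step 2. The inscribed ball.}
Define
\[
r=\tfrac12a\rho\psi'(y),\qquad O=P+r\nu_0+\sqrt q\,p,\qquad
R^2=q+|O-P|^2 .
\]
By \eqref{eq:size} and \eqref{eq:pb},
\begin{equation}\label{eq:R}
c\rho\le r,R\le C\rho,\qquad r\le R+\sqrt q\,|p|\le R(1+Cy).
\end{equation}
With $O$ kept fixed, we can write at every configuration
\begin{equation}\label{eq:FO}
F=\int|X-O|^2\,d\mu-\Big[|P-O|^2+\Psi\big(N(P-Z)-\tau,\rho(P)\big)\Big].
\end{equation}
The point $O$ was chosen so that the gradient of the bracket with respect
to $P$ vanishes at the extremal configuration. Replace $\mu$ by
$(1-t)\mu+t\delta_X$ and differentiate at $t=0^+$. We get $|X-O|\ge R$
for all $X\in M$. As $\int|X-O|^2d\mu=R^2$, the measure $\mu$ is carried
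by the sphere $|X-O|=R$.

On this sphere the barycenter determines the variance. By
Carath\'eodory's theorem we may therefore assume that
$\mu=\sum_im_i\delta_{X_i}$ is a finite sum with $m_i>0$. The open ball
of radius $R$ about $O$ is small, misses $M$ and contains $P$, so it lies
above $M$. Since $u$ is Lipschitz, the unit vectors $\nu_i=(O-X_i)/R$
have positive last component.

Let $S\ne\{0\}$ be the span of the vectors $X_i-X_j$. Write
$\eta=\eta^S+\eta^\perp$ for the orthogonal decomposition with respect
to $S$. We have
\[
O-X_i=h-Y_i,\qquad h\perp S,\quad Y_i\in S,\quad|Y_i|=\ell,
\]
where $h$ and $\ell$ do not depend on $i$. With $\bar Y=\sum m_iY_i$,
we get $O-P=h-\bar Y$ and $\ell^2=q+|\bar Y|^2$. Define
\[
J_i\eta=\eta^\perp+\ell^{-2}(h\cdot\eta)\,Y_i,\qquad\eta\in\R^{n+1}.
\]
Then $J_i\eta\perp\nu_i$, $J_i\eta-\eta\in S$, and $J_i=0$ on $S$. We
apply the Cauchy--Schwarz inequality to
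$h\cdot\eta=(O-P)\cdot\eta+\bar Y\cdot\eta^S$ and obtain
\begin{equation}\label{eq:J}
|J_i\eta|^2=|\eta^\perp|^2+\frac{(h\cdot\eta)^2}{q+|\bar Y|^2}
\le|\eta|^2+\frac{((O-P)\cdot\eta)^2}{q}.
\end{equation}
For $\eta\in\Pi$ the last term equals $(d\cdot\eta)^2$, where $d$ is the
orthogonal projection of $p$ to $\Pi$.

\medskip\noindent\emph{Step 3. The second variation.}
Put $f_i=f(X_i,\nu_i)$, $f_0=f(Z,\nu_0)$ and
\[
\ddot\Psi[\xi,\eta]=\frac{d^2}{dt^2}\Big|_{t=0}
\Psi\big(N(V+t(\eta-\xi))-\tau,\ \rho(P+t\eta)\big).
\]
We claim that there are forms $A_i$ on $\nu_i^\perp$ and $A_0$ on $\Pi$
which satisfy (a) and (b) of Lemma \ref{lem:sums} with $X_0=Z$, such that
$B_i:=I-RA_i\ge0$ for $i\ge1$, and
\begin{equation}\label{eq:second}
rA_0(\xi)+\sum_im_iB_i(J_i\eta)\ge|\eta|^2+\tfrac12\ddot\Psi[\xi,\eta]
-q(|\xi|^2+|\eta|^2)
\end{equation}
for all $\xi\in\Pi$ and $\eta\in\R^{n+1}$.

To see this, list each $X_i$ twice, each time with mass $m_i/2$. Regard
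$F$ as a function of these points, of $Z$, and of the masses, whose sum
is kept equal to $1$. By \eqref{eq:FO}, its gradient in each copy of
$X_i$ is $-m_iR\nu_i$, and $D_ZF=2r\nu_0$. For each $\epsilon>0$, Lemma
\ref{lem:sums} gives forms $A_i^\pm$ and $A_0$. The average
$\frac12(A_i^++A_i^-)$ satisfies (a) by concavity. Moving the two copies
of $X_i$ with opposite velocities leaves $P$ fixed, so (c) gives
\[
\tfrac R2(A_i^++A_i^-)\le(1+\epsilon/m_i)I .
\]
By \eqref{eq:basic} the averages stay bounded as $\epsilon\to0$. Along a
subsequence they converge to forms $A_i$ which satisfy (a) and
$B_i\ge0$.

Now give $Z$ the velocity $\xi$, and give both copies of $X_i$ the
velocity $J_i\eta$. Since $\eta-\sum m_iJ_i\eta\in S$, we can choose the
velocities of the masses, linearly in $\eta$ and with sum zero, so that
$P$ has velocity $\eta$. In \eqref{eq:FO} the acceleration of $P$ does
not contribute, by the choice of $O$. The mixed terms in the integral
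vanish because $J_i\eta\perp X_i-O$. Thus
\[
D^2F(\mathbf v)=2\sum_im_i|J_i\eta|^2-2|\eta|^2-\ddot\Psi[\xi,\eta].
\]
So (c) gives \eqref{eq:second} with $o(1)$ in place of the factor $q$, as
$\epsilon\to0$ along the subsequence. We fix $A_0$ for a small enough
$\epsilon$, and the claim follows. Note that $|RA_i|\le\tr(RA_i)\le n$,
so $|B_i|\le C$.

\medskip\noindent\emph{Step 4. Variations that change $s$.}
Suppose that $\eta-\xi=\dot s\,e$ and $|\xi|+|\eta|\le C$. The function
$N$ is linear along the ray through $V$. If $\dot\rho,\ddot\rho$ denote
the derivatives of $\rho$ in the direction $\eta$, then
$|\dot\rho|+|\ddot\rho|\le C\beta^2\varepsilon$ and
\begin{align*}
\ddot\Psi&=\psi''(\dot s-y\dot\rho)^2+2\psi'\dot s\dot\rho
+2(\psi-y\psi')\dot\rho^2+\rho(2\psi-y\psi')\ddot\rho\\
&\ge\psi''(\dot s-y\dot\rho)^2-C\beta^2\varepsilon ,
\end{align*}
where $\psi,\psi',\psi''$ are evaluated at $y$. We use this in
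\eqref{eq:second} twice.

First let $\eta$ be a unit vector in $S$, and let
$\xi=\eta-(DN\cdot\eta)e\in\Pi$. Then $J_i\eta=0$, so
$rA_0(\xi)\ge\frac12$. Hence the largest eigenvalue of $rA_0$ satisfies
\begin{equation}\label{eq:top}
\lambda_{\max}(rA_0)\ge c .
\end{equation}
Next let $\xi=0$ and $\eta=e$. Since $|y\dot\rho|\le\frac12$, we get
$\sum m_iB_i(J_ie)\ge\frac18\psi''(y)-C$. The vector $e-\nu_0/a$ is
bounded and lies in $\Pi$, so its image under $J_i$ is bounded by
\eqref{eq:J}. As $0\le B_i\le CI$, we conclude that
\begin{equation}\label{eq:gain}
\sum_im_iB_i(J_i\nu_0)\ge c\,\psi''(y)-C .
\end{equation}

\medskip\noindent\emph{Step 5. Transport of the forms $A_i$ to $\Pi$.}
Put $g=I+\frac54d\otimes d$ on $\Pi$, and $\zeta=\sqrt{q/6}\,\nu_0/R$.
Then $|\zeta|^2\le1/6$ and $((O-P)\cdot\zeta)^2\le q/6$. For
$\eta\in\Pi$ and $t\in\R$, \eqref{eq:J} gives
\[
|J_i(\eta+t\zeta)|^2\le|\eta|^2+\frac{t^2}{6}
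+\Big(|d\cdot\eta|+\frac{|t|}{\sqrt6}\Big)^2\le g(\eta)+t^2 .
\]
So Lemma \ref{lem:contract} applies with $A=RA_i$, $J=J_ig^{-1/2}$ and
$j=J_i\zeta$. It yields forms $G_i\in\Gamma_2$ on $\Pi$. Since
$B_i(J_i\zeta)\le C$ and $f_i\ge\lambda$, they satisfy
\[
\sqrt{\sigma_2(G_i)}\ge R\big(\sqrt{f_i}+c\,B_i(J_i\zeta)\big).
\]
Let $G=\sum m_iG_i\in\Gamma_2$. Then $|G|\le C$, and for $\eta\in\Pi$
\begin{equation}\label{eq:G}
(g^{1/2}Gg^{1/2})(\eta)=|\eta|^2+\tfrac54(d\cdot\eta)^2
-\sum_im_iB_i(J_i\eta).
\end{equation}

From $R\nu_i-r\nu_0=\sqrt q\,p+P-X_i$ we get
$|\nu_i-\nu_0|\le2(\sqrt q\,|p|+|X_i-P|)/R$. Since
$\sum m_i|X_i-P|\le\sqrt q$, it follows from \eqref{eq:size} and
\eqref{eq:R} that
\[
\sum_im_i\big(|X_i-Z|+|\nu_i-\nu_0|\big)\le C\sqrt y .
\]
By \eqref{eq:f} and the concavity of $\omega$, this implies
$\sum m_i\sqrt{f_i}\ge\sqrt{f_0}-C\omega(\sqrt y)$. Also
$cy\le q/R^2\le Cy$. The concavity of $\sqrt{\sigma_2}$ and
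\eqref{eq:gain} now give
\begin{equation}\label{eq:lower}
\sqrt{\sigma_2(G)}\ge
R\Big(\sqrt{f_0}+c\,y\psi''(y)-C\omega(\sqrt y)-Cy\Big).
\end{equation}

\medskip\noindent\emph{Step 6. Variations that keep $s$ fixed.}
Let $\xi,\eta\in\Pi$. Then $DN\cdot(\eta-\xi)=0$, so
\[
\ddot\Psi[\xi,\eta]=\rho\psi'(y)\,D^2N(\eta-\xi)+D_P^2\Psi(\eta).
\]
By \eqref{eq:N} we have $\frac12\rho\psi'D^2N\ge-\vartheta^{-1}I$, where
$\vartheta=cy\le1$. Put $G'=g^{1/2}Gg^{1/2}+\frac12d\otimes d$. Combining
\eqref{eq:second}, \eqref{eq:DPsi} and \eqref{eq:G}, we obtain
\begin{equation}\label{eq:tang}
rA_0(\xi)\ge G'(\eta)+b\,D^2w(\eta)-\frac{|\eta-\xi|^2}{\vartheta}
-q(|\xi|^2+|\eta|^2).
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
A_0\in\Gamma_2,\qquad\sigma_2(rA_0)\ge\sigma_2(G)+c\beta q .
\end{equation}

\emph{Case 1: $G\ge-\frac25I$.} Take $\eta=\xi$ and put
$\gamma=c_0\beta q/6$. By \eqref{eq:pb} we have $c_0b-2q\ge\gamma$, so
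\[
A:=rA_0-\gamma I\ \ge\ G'+b\,(D^2w-c_0I)|_\Pi .
\]
By Lemma \ref{lem:rankone} and \eqref{eq:w}, $A\in\Gamma_2$ and
$\sigma_2(A)\ge\sigma_2(G)$. Hence $A_0\in\Gamma_2$, and
$\tr(rA_0)\ge c$ by \eqref{eq:basic} and \eqref{eq:top}. Then
\eqref{eq:claim} follows from
\[
\sigma_2(rA_0)-\sigma_2(A)
=\frac{n-1}{2}\,\gamma\,\big(\tr A+\tr(rA_0)\big)\ge c\gamma .
\]

\emph{Case 2: $G$ has an eigenvalue less than $-\frac25$.} Let $e_0$ be a
unit eigenvector for it, and take
$\eta=\xi-\frac\vartheta5(\xi\cdot e_0)e_0$. Then $|\eta|\le|\xi|$ and
\[
G(\eta)-\frac{|\eta-\xi|^2}{\vartheta}\ge
G(\xi)+\frac{\vartheta}{25}(\xi\cdot e_0)^2 .
\]
Since $|G'-G|\le C|p|^2$, \eqref{eq:tang} and \eqref{eq:pb} give
\[
rA_0\ge G+\frac{\vartheta}{25}\,e_0\otimes e_0
-C\beta^2\varepsilon^2y\,I .
\]
Here $\tr G\ge\frac25$ by \eqref{eq:basic}, and $T(G)(e_0)\ge\frac25$. So
the right hand side has positive trace, and by \eqref{eq:expand} its
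$\sigma_2$ is at least $\sigma_2(G)+cy-C\beta^2\varepsilon^2y$. As
$\beta\varepsilon$ is small and $\beta q\le2\beta\varepsilon^2y\le y$,
we again obtain \eqref{eq:claim}.

\medskip\noindent\emph{Step 7. Choice of $\psi$, $\beta$ and
$\varepsilon$.}
By \eqref{eq:claim} and property (b), $\sigma_2(G)\le r^2f_0-c\beta q$.
Using \eqref{eq:size} and \eqref{eq:R}, we deduce
\[
\sqrt{\sigma_2(G)}\le r\sqrt{f_0}-c\,r\beta y
\le R\big(\sqrt{f_0}+Cy-c\beta y\big).
\]
Comparison with \eqref{eq:lower} gives
\begin{equation}\label{eq:final}
y\psi''(y)+\beta y\le C_1\big(\omega(\sqrt y)+y\big),\qquad
C_1=C_1(n,L,\lambda,c_0).
\end{equation}
By \eqref{eq:dini} there is $y_0>0$ with
$C_1\int_0^{2y_0}t^{-1}\omega(\sqrt t)\,dt\le0.01$. Let $\chi$ be
continuous with $0\le\chi\le1$, equal to $1$ on $[0,y_0]$ and to $0$ on
$[2y_0,\infty)$. Define $\psi$ by
\[
\psi(0)=0,\qquad\psi'(0)=1,\qquad
\psi''(t)=C_1\chi(t)\,\frac{\omega(\sqrt t)}{t}.
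\]
Then \eqref{eq:psi} holds. If $y\le y_0$, then \eqref{eq:final} says that
$\beta\le C_1$. If $y>y_0$, it implies
$\beta\le C_1(1+\omega(\sqrt{y_0})/y_0)$, because $\omega(\sqrt t)/t$ is
nonincreasing. We fix $\beta$ larger than this number and than
$\max(10,12/c_0)$, and then fix $\varepsilon$ small. This is a
contradiction, so \eqref{eq:var} holds.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}
The case $n=2$ reduces to $n=3$ by adding a variable $x_3$ on which $u$
does not depend. Indeed, a test function $\phi$ has $\phi_3=0$ at the
contact point, and after a small perturbation $\phi_{33}\ne0$. Its
restriction to a suitable plane is a test function for $u$ whose Hessian
is the Schur complement $Q$ of $\phi_{33}$. We have
$D^2\phi\ge Q\oplus0$ for contact from above, and $D^2\phi\le Q\oplus0$
for contact from below. So the extended function is a viscosity
solution. Only normals with $\nu_3=0$ occur, and $f$ extends to the other
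normals with \eqref{eq:f} preserved.

So let $n\ge3$ and $L\ge1$. Translate any point of the graph over $B_7$
to the origin, and take $w$ from Theorem \ref{thm:cutoff}. For
$|x|\le1/8$ and $|h|\le c_0/L$, let $\mu$ give mass $\frac12$ to each of
the points of $M$ above $x\pm h$. Then $q\le(1+L^2)|h|^2$, and
$P_{n+1}-u(x)\le c_0$. If this height is positive, then $w(P)\ge c_0$.
Theorem \ref{thm:var} therefore gives
\[
u(x+h)+u(x-h)-2u(x)\le C_2|h|^2,\qquad
C_2=\frac{2(1+L^2)}{\varepsilon c_0^\beta}.
\]
Hence $u-\frac{C_2}{2}|x|^2$ is concave in $B_7$.

For the lower bound we use the regularization of Lasry--Lions \cite{LL}.
For small $\delta>0$ and $x\in B_5$, let
\[
u^\delta(x)=\max_{y\in\overline B_6}
\Big(u(y)-\frac{|x-y|^2}{2\delta}\Big).
\]
This function is $L$-Lipschitz and semiconvex. If $2\delta C_2\le1$, then
$u(y)-\frac{|x-y|^2}{2\delta}-C_2|x|^2$ is concave in $(x,y)$. So
$u^\delta\in C^{1,1}$ and $D^2u^\delta\le2C_2I$. A function touching
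$u^\delta$ from above has a translate touching $u$ from above. Thus the
graph of $u^\delta$ has nonnegative mean curvature almost everywhere,
and it follows that $|D^2u^\delta|\le C(n,L)C_2$. Letting $\delta\to0$,
we get the same bound for $D^2u$ in $B_5$. This proves \eqref{eq:est}.

Now let $\omega(r)=K_0r^\alpha$. In $B_5$ the matrix
$a(x)=W^{-1/2}(I+Du\otimes Du)^{-1/2}$ is Lipschitz, and
$\tilde f(x)=f(X(x),\nu(x))$ belongs to $C^\alpha$, both with controlled
norms. Almost everywhere $\sigma_2(aD^2u\,a)=\tilde f$, and $aD^2u\,a$
lies in the compact set
$\mathcal B=\{B\in\Gamma_2:\sigma_2(B)\ge\lambda,\ |B|\le C\}$. By
\eqref{eq:garding} and \eqref{eq:basic}, the operator
\[
\mathcal F(A)=\min_{B\in\mathcal B}\frac{\tr(T(B)A)}{2\sqrt{\sigma_2(B)}}
\]
is concave and uniformly elliptic, and equals $\sqrt{\sigma_2}$ on
$\mathcal B$. So $u$ is a strong solution, hence a viscosity solution, of
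$\mathcal F(aD^2u\,a)=\tilde f^{1/2}$. The theorems of Evans--Krylov and
Caffarelli for concave uniformly elliptic equations with H\"older data
\cite[Theorems 6.6 and 8.1]{CC} give an interior $C^{2,\alpha_0}$
estimate for some $\alpha_0>0$.

It remains to reach the exponent $\alpha$. Let $u_0$ be the quadratic
Taylor polynomial of $u$ at a point $x_0$. By \eqref{eq:expand}, $u-u_0$
solves a uniformly elliptic linear equation with constant coefficients,
whose right hand side is $O(|x-x_0|^\alpha+|x-x_0|^{2\alpha_0})$. The
pointwise Schauder estimate improves $\alpha_0$ to
$\min(\alpha,2\alpha_0)$, and finitely many repetitions give
\eqref{eq:schauder}. The local regularity in all of $B_{10}$ follows by
scaling.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:barrier}}

\begin{proof}
The barrier is built from the function $v-x\cdot Dv$, which was
introduced into these problems by Guan--Qiu \cite{GQ}. Constants depend
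on $n,t_0,C_0,r$. Note that $H\ge\sqrt{2t_0}$.

Let $X_k=\partial X/\partial x_k$ and $v_k=\partial v/\partial x_k$. We
have $v_k=-W\nu_k$ and $v-x\cdot Dv=W\,X\cdot\nu$. So \eqref{eq:geom} and
\eqref{eq:drift} give
\[
\tilde\cL v_k=0,\qquad\tilde\cL(v-x\cdot Dv)=-2tW,\qquad
\nabla_iv_k=W\kappa_i\,e_i\cdot X_k .
\]
Since $\sum_k(e_i\cdot X_k)^2\ge1$, we have
$\sum_k|\nabla v_k|_T^2\ge K$. Also $|\nabla\log W|_T^2\le CK$. Put
\[
\zeta=v-x\cdot Dv+\frac b2|Dv|^2,\qquad b=\frac{r}{2C_0}.
\]
Then $\tilde\cL\zeta\ge bK-C$, and hence
$\cL\zeta\ge\frac b2K-C-C_3|\nabla\zeta|_T^2$ for a constant $C_3\ge1$.
The function $g=e^{C_3\zeta}$ therefore satisfies
\[
c\le g\le C,\qquad\cL g\ge cK-C,\qquad\nabla_ig=-\kappa_iV_i,
\]
where $V=C_3gW\sum_k(x_k-bv_k)X_k$ and $V_i=V\cdot e_i$. Let
$U=\nabla|x|^2/2$. On the annulus $r\le|x|\le1/2$ we have $|U|+|V|\le C$
and
\[
U\cdot V=C_3gW\,x\cdot(x-bDv)\ge c .
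\]
So at each point of the annulus there is an index $i$ with
\begin{equation}\label{eq:index}
U_iV_i>0,\qquad|U_i|\ge c,\qquad|V_i|\ge c .
\end{equation}

Put $\Phi=\epsilon g-|x|^2/2$, where $\epsilon\in(0,1)$ is a small
constant with $\epsilon g<1/16$. Then
\[
\cL\Phi\ge c\epsilon K-CH,\qquad
\nabla_i\Phi=-(U_i+\epsilon\kappa_iV_i).
\]
Consider a point of the annulus where $\cL\Phi\le0$, so that
$K\le CH/\epsilon$. Take $i$ as in \eqref{eq:index}. If $i=1$, then
$|\nabla_1\Phi|\ge c\epsilon\kappa_1\ge c\epsilon H$, while
$T^{11}\ge t_0/H$. If $i\ge2$, then $T^{ii}\ge H/4$, so
$\epsilon|\kappa_i|\le C\sqrt\epsilon$, and $|\nabla_i\Phi|\ge c$ when
$\epsilon$ is small. In both cases $|\nabla\Phi|_T^2\ge c\epsilon^2H$.
Consequently, for a large constant $m$,
\[
\cL e^{m\Phi}=me^{m\Phi}\big(\cL\Phi+m|\nabla\Phi|_T^2\big)>0
\]
on the whole annulus.

We have $\Phi<1$ everywhere, $\Phi<-1/16$ on $\partial B_{1/2}$, and
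$\Phi>-1/32$ on $B_{1/4}$. The maximum principle gives
\[
\varphi\ge e^{-m}\big(e^{m\Phi}-e^{-m/16}\big)\inf_{B_r}\varphi
\]
on the annulus, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

Wang \cite{Wang} showed that continuity of the right hand side does not
give a $C^{1,1}$ bound for the Monge--Amp\`ere equation. We need an
example for each prescribed modulus.

\begin{proof}
By adding variables on which the solution does not depend, we may assume
$n=2$. By a dilation, it is enough to construct examples on $B_1$ with
modulus $C\omega$. We may also assume $\omega\le1$.

Let $\tilde\omega(r)=\int\omega(rs)\chi(s)\,ds$, where $\chi\ge0$ is
smooth, is supported in $(\frac12,1)$, and has integral one. Then
$\omega/2\le\tilde\omega\le\omega$ and
$r^k|\tilde\omega^{(k)}(r)|\le C_k\omega(r)$. For a small fixed
$\epsilon>0$ and for $0<\delta<1$, put
\[
a(t)=\epsilon\int_{t+\delta}^1\frac{\tilde\omega(r)}{r}\,dr .
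\]
Since $\omega(r)/r$ is nonincreasing, for $0<t\le1$ we have, uniformly
in $\delta$,
\begin{equation}\label{eq:a}
t^k|a^{(k)}(t)|\le C\epsilon\,\omega(t)\quad(k=1,2,3),\qquad
e^{|a(t)|}\le(2/t)^\epsilon .
\end{equation}
Define $u\ge0$ implicitly by
\[
2u=e^{a(u)}x_1^2+e^{-a(u)}x_2^2 .
\]
By \eqref{eq:a}, these level ellipses are strictly nested, the one at
level $1$ encloses $B_1$, and the implicit function theorem applies. So
$u$ is smooth in $B_1$, and $Du(0)=0$. Since \eqref{eq:dini} fails,
$u_{11}(0)=e^{a(0)}\to\infty$ as $\delta\to0$.

For $0<t<1$, consider
\[
U(z)=t^{-1}u\big(\sqrt t\,e^{-a(t)/2}z_1,\ \sqrt t\,e^{a(t)/2}z_2\big).
\]
It satisfies $2U=e^{b(U)}z_1^2+e^{-b(U)}z_2^2$ with $b(s)=a(ts)-a(t)$. By
\eqref{eq:a}, on the circle $\{U=1\}$ the derivatives of $U-|z|^2/2$ up
to order three are $O(\epsilon\,\omega(t))$. Moreover
$h:=\det D^2u$ equals $\det D^2U$ at corresponding points. Thus $D^2u>0$,
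and on $\{u=t\}$
\begin{gather*}
|Du|\le Ct^{1/2}e^{|a(t)|/2}\le L,\qquad|h-1|\le C\epsilon\,\omega(t),\\
|Dh|\le C\omega(t)\,t^{-1/2}e^{|a(t)|/2}\le C\omega(t)/t ,
\end{gather*}
with $L$ and $C$ independent of $\delta$. For small $\epsilon$ we have
$\frac12\le h\le2$.

Let $x,x'\in B_1$ be at distance $r$. If $u\le r$ somewhere on the
segment joining them, then $u\le(1+L)r$ at both ends, and we use the
bound for $h-1$. Otherwise we integrate the bound for $Dh$ along the
segment. In both cases $|h(x)-h(x')|\le C\omega(r)$. The Gauss curvature
of the graph is $h/W^4$, so $u$ solves \eqref{eq:main} with
\[
f(X,\nu)=h(x)\,\max\big(\nu_3,(1+L^2)^{-1/2}\big)^4 .
\]
Since $\omega(r)\ge cr$ for $r\le2$, this function satisfies
\eqref{eq:f} with modulus $C\omega$, uniformly in $\delta$.
\end{proof}

\end{document}
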